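\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}\newcommand{\LL}{\mathcal L}\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Lip}{Lip}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Leb}{Leb}

\title[Jacobi--Perron statistics at a single denominator]{Statistics for finite orbits of the Jacobi--Perron algorithm at a single denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional Jacobi--Perron expansions of the rational points with one given denominator $q$. For multiplicative weights on the digits we prove a quasi-power formula with a power saving in $q$. There is no average over $q$ and no exceptional set. This gives multidimensional central and local limit theorems with error terms. It also gives an asymptotic count of the expansions with bounded digits, and hence the analogue of Zaremba's conjecture for Jacobi's algorithm.
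\end{abstract}

\maketitle

\section{Introduction}

The digits of a continued fraction with a prescribed denominator $q$ are tied together by a Diophantine equation, which puts them outside the direct reach of ergodic theory. For ordinary continued fractions the mean length was found by Heilbronn \cite{Hei} and Porter \cite{Por}. The finer laws of Hensley \cite{Hen} and Baladi--Vall\'ee \cite{BV} require an average over $q$, which Kim--Lee \cite{KL} have just removed from the Central Limit Theorem (CLT). The local limit theorem at a single denominator appears to be open. So does the asymptotic count of the numerators with bounded digits. (See Bourgain--Kontorovich \cite{BK} for almost all $q$, and \cite{Shk,Zha} for announced proofs that such numerators always exist.)

In higher dimensions, Berth\'e, Cantrell, Lee and Pollicott \cite{BCLP} proved a CLT and large deviation bounds for finite orbits of the Brun and Jacobi--Perron algorithms. They average over denominators and obtain no rate of convergence. In this article we establish the whole Baladi--Vall\'ee picture, at each individual denominator, for Jacobi's original two-dimensional algorithm. We know of no earlier fixed denominator result for this algorithm, even for the mean.

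For integers $0\le v_1,v_2<v_0$ with $v_1\neq0$, one step of the algorithm is
\[
T(v_0,v_1,v_2)=(v_1,\ v_2-av_1,\ v_0-bv_1),\qquad a=\lfloor v_2/v_1\rfloor,\quad b=\lfloor v_0/v_1\rfloor .
\]
The pair $j=(a,b)$ is the \emph{digit}. We iterate until the middle entry vanishes. Let $\Omega_q$ be the set of triples $(q,v_1,v_2)$ with $0\le v_1,v_2<q$ and greatest common divisor $1$, with uniform probability $\PP_q$ and expectation $\E_q$. It has $\varphi_2(q)$ elements, where $\varphi_k(q)=q^k\prod_{p\mid q}(1-p^{-k})$. Here are two concrete consequences of our work.

\begin{theorem}\label{thm:intro}
\begin{enumerate}[(i)]
\item There are $\Lambda,\Sigma>0$ such that, uniformly in $q\ge2$ and $k$,
\[
\PP_q(\text{exactly $k$ steps})=\frac{1}{\sqrt{2\pi\Sigma\log q}}\exp\Big(-\frac{(k-\Lambda\log q)^2}{2\Sigma\log q}\Big)+O\Big(\frac1{\log q}\Big).
\]
\item There is $\delta>0$ with the following property. For every large $B$ there are $C_B>0$ and $\sigma_B<0$, with $\sigma_B\to0$ as $B\to\infty$, such that the number of $v\in\Omega_q$ which reach $(1,0,0)$ using only digits with $a,b\le B$ is
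\[
C_B\,\varphi_2(q)\,q^{\sigma_B}\big(1+O(q^{-\delta})\big).
\]
\end{enumerate}
\end{theorem}

\subsection{The setting}
The digits lie in $\mathcal J=\{(a,b):0\le a\le b,\ b\ge1\}$. In the coordinates $x=(v_1/v_0,v_2/v_0)$ the algorithm is the map $T(x)=(\{x_2/x_1\},\{1/x_1\})$ of the square $I=(0,1)^2$. It has an absolutely continuous invariant probability $\mathfrak m$, with entropy $h(T)=-3\int\log x_1\,d\mathfrak m$.

A \emph{weight} is a bounded function $\omega:\mathcal J\to\C$. Besides the supremum norm we use
\[
\|\omega\|_*=\sum_{(a,b)\in\mathcal J}|\omega(a,b)|\,b^{-5/2}.
\]
We also allow a function $\tau$ of the final triple, with $|\tau|\le1$. If $v$ has digits $j_1,\dots,j_n$, we put
\[
W(v)=\omega(j_1)\cdots\omega(j_n)\,\tau(T^nv).
\]

\subsection{The results}
The main theorem is the following.

\begin{theorem}\label{thm:main}
\begin{enumerate}[(a)]
\item There are $\varepsilon,\delta>0$ such that, if $\|\omega\|_\infty\le1+\varepsilon$ and $\|\omega-1\|_*\le\varepsilon$, then
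\[
\E_q(W)=C(\omega,\tau)\,q^{\sigma(\omega)}+O(q^{-\delta})
\]
for all $q\ge1$, with an absolute implied constant and with $|\sigma(\omega)|\le\delta/2$. The functions $\sigma$ and $C(\cdot,\tau)$ are continuous for $\|\cdot\|_*$, holomorphic along holomorphic families of weights, and real when $\omega,\tau$ are real. Moreover $\sigma(1)=0$, $C(1,1)=1$, and $C(1,\tau)>0$ when $\tau$ is the indicator of $(1,0,0)$.
\item For each $\varepsilon'>0$ there is $\delta'>0$ such that $\E_q(W)=O_{\varepsilon'}(q^{-\delta'})$ whenever $\|\omega\|_\infty\le1$ and $\|\omega-1\|_*\ge\varepsilon'$.
\end{enumerate}
\end{theorem}

Now let $\mathbf c:\mathcal J\to\Z^d$ be a bounded cost whose values generate $\Z^d$. Write $\overline N(v)=\mathbf c(j_1)+\dots+\mathbf c(j_n)$ and $\Lambda=\frac{3}{h(T)}\int\mathbf c(j_1(x))\,d\mathfrak m(x)$.

\begin{theorem}\label{thm:laws}
There are $\delta>0$, a vector $\Lambda_0$, a matrix $\Sigma_0$ and a positive definite matrix $\Sigma$ such that the following hold for $q\ge2$.
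\begin{enumerate}[(i)]
\item Under $\PP_q$, the vector $\overline N$ has mean $\Lambda\log q+\Lambda_0+O(q^{-\delta})$ and covariance $\Sigma\log q+\Sigma_0+O(q^{-\delta})$.
\item For each $\eta>0$ there is $\eta'>0$ with $\PP_q(|\overline N-\Lambda\log q|>\eta\log q)\ll q^{-\eta'}$.
\item The law of $(\overline N-\Lambda\log q)/\sqrt{\log q}$ tends to the centred Gaussian law with covariance $\Sigma$. For $d=1$ the distribution functions differ by $O(1/\sqrt{\log q})$.
\item Uniformly in $k\in\Z^d$, with $u=(k-\Lambda\log q)/\sqrt{\log q}$,
\[
\PP_q(\overline N=k)=\frac{e^{-\langle u,\Sigma^{-1}u\rangle/2}}{(2\pi\log q)^{d/2}\sqrt{\det\Sigma}}+O\big((\log q)^{-(d+1)/2}\big).
\]
\end{enumerate}
\end{theorem}

\subsection{An overview of the proofs}
As in \cite{BK}, we cut an expansion in two. The denominator becomes a scalar product $r\cdot v$ in $\Z^3$. Here $r$ is the first row of the matrix of the initial part and $v$ is the remaining triple. We count solutions of $r\cdot v=q$ with $|v|$ slightly larger than $q^{1/3}$, using three ingredients.

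The major arcs are handled by transfer operators twisted by congruences, in the manner of \cite{Dol,BV,BGS}.

The minor arcs are borderline in three variables. We treat them for arbitrary coefficients by Linnik's dispersion method and Weil's bound (Proposition \ref{prop:bilinear}).

That estimate is useful only if few words share the same row $r$. For this algorithm the row does not determine the word, because the transposed branches overlap. We show that typical multiplicities are nevertheless smaller than any power of $q$ (Proposition \ref{prop:rows}). The proof uses the dimension theory of Furstenberg measures. The related results of Hochman--Rapaport \cite{HR} and Li--Pan--Xu \cite{LPX} concern finitely many maps, so they do not apply here.

Section \ref{sec:examples} contains the examples. Section \ref{sec:operators} treats the transfer operators, and Section \ref{sec:proofs} contains the other two ingredients and the proofs of the theorems.

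\section{Application: Examples}\label{sec:examples}

\subsection{Frequencies of digits}
The cost $\mathbf c=1$ counts the steps, and Theorem \ref{thm:laws}(iv) gives Theorem \ref{thm:intro}(i) with $\Lambda=3/h(T)$. For distinct digits $j^{(1)},\dots,j^{(d)}$, take for $\mathbf c$ the vector of their indicators. Then $\overline N$ is the vector of digit counts studied in \cite{BCLP}.

\subsection{Bounded digits}
Let $\omega_B$ be the indicator of $\{b\le B\}$ and $\tau$ the indicator of $(1,0,0)$. Since $\|\omega_B-1\|_*\ll B^{-1/2}$, Theorem \ref{thm:main}(a) applies for large $B$. By continuity $C_B=C(\omega_B,\tau)$ is bounded below by a positive constant and $\sigma_B=\sigma(\omega_B)\to0$. Part (b) forces $\sigma_B<0$. This proves Theorem \ref{thm:intro}(ii).

\subsection{Remarks}
We do not treat the Jacobi--Perron algorithm in dimension three or more. The proof of Lemma \ref{lem:entropy} is planar and uses that the second Lyapunov exponent is negative. Nor does the method reach ordinary continued fractions. In $\Z^2$ the equation $r\cdot v=q$ has too few solutions for an estimate with arbitrary coefficients.

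\section{Spectral properties of transfer operators}\label{sec:operators}

If $v$ has digit $j=(a,b)$, then $v=M_jTv$, where
\[
M_j=\begin{pmatrix}b&0&1\\1&0&0\\a&1&0\end{pmatrix}\in\SL_3(\Z).
\]
Rows and columns are indexed by $0,1,2$. A \emph{word} is a finite sequence of digits in which a digit with $a=b$ is never followed by one with $a=0$. It is \emph{full} unless its last digit has $a=b$. A full word may be followed by any word.

For a word $w$, let $M_w$ and $\omega(w)$ be the products over its digits, and let $h_w$ be the projective action of $M_w$. Its domain $I_w$ is $I$ if $w$ is full, and $I\cap\{x_1<x_2\}$ otherwise. The cylinders $h_w(I_w)$ with $|w|=n$ partition $I$ up to a null set. Let $r(w)=(r_0,r_1,r_2)$ be the first row of $M_w$, and put
\[
q(w)=r_0,\qquad y(w)=r(w)/r_0,\qquad \hat x=(1,x_1,x_2),\qquad \mathcal C^*=\{r:r_0\ge r_2\ge r_1\ge0\}.
\]

\begin{lemma}\label{lem:basic}
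\begin{enumerate}[(i)]
\item The row $r(w)$ lies in $\mathcal C^*$ and no entry of $M_w$ exceeds $q(w)$. Also $q(w)\gg(4/3)^{|w|}$ and $q(w)q(w')\le q(ww')\le3q(w)q(w')$.
\item The Jacobian of $h_w$ is $J_w(x)=(r(w)\cdot\hat x)^{-3}\asymp q(w)^{-3}$. We have $\sum_{|w|=n}q(w)^{-3}\asymp1$, also when the sum is restricted to full words, and $\sum_{|w|=n}q(w)^{-5/2}\le C^n$.
\item There is $\rho<1$ with $\Lip(h_w)\ll\rho^{|w|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are classical. The columns of $M_w$ are the first columns for the prefixes of lengths $n$, $n-2$, $n-1$, and first columns represent points of $\overline I$. Together with $rM_j=(br_0+r_1+ar_2,r_2,r_0)$ this gives (i). For (ii), add up the areas of the cylinders, and note that the full digit $(1,2)$ may follow any word.

For (iii), $h_w(x)$ is a convex combination of the three points given by the columns, with uniformly Lipschitz coefficients. Each new point is a convex combination of the previous three, with coefficient at least $1/3$ on the latest. So the diameter of their triangle shrinks by a factor $8/9$ every two steps.
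\end{proof}

\begin{lemma}\label{lem:nonconc}
There is $\kappa_0>0$ such that, for all $y$, all $0<\eta<1$ and all $n\ge\log(1/\eta)$, the sum of $q(w)^{-3}$ over $|w|=n$ with $|y(w)-y|\le\eta$ is $O(\eta^{\kappa_0})$.
\end{lemma}

\begin{proof}
Choose $w$ with probability proportional to $q(w)^{-3}$ and reveal its digits from the right. By Lemma \ref{lem:basic}, given a suffix $u$, each of $(0,1)$ and $(0,3)$ is the next digit with probability at least some $c>0$. For words ending in these digits, the last coordinate of $y(\cdot)$ lies in $[\frac12,1]$ and $[\frac14,\frac13]$ respectively. Appending $u$ shrinks projective distances by a factor at most $O(q(u)^3)$. So, while $q(u)\le c'\eta^{-1/3}$, one of the two digits excludes $|y(w)-y|\le\eta$.

For the suffix of length $k$, the expectation of $q(u)^{1/2}$ is $O(C^k)$. The probability in question is therefore $O((1-c)^k+C^k\eta^{1/6})$. Take for $k$ a small multiple of $\log(1/\eta)$.
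\end{proof}

Let $P$ be the disjoint union of the closed triangles $P_1=\overline I\cap\{x_1\le x_2\}$ and $P_2=\overline I\cap\{x_1\ge x_2\}$. All digits act on $P_1$, and those with $a<b$ act on $P_2$. The image is taken in $P_1$ if $a\ge1$ and in $P_2$ if $a=0$. For a unitary representation $\pi$ of $\SL_3(\Z)$ on $\mathcal H$ and a Lipschitz function $f:P\to\mathcal H$, set
\[
\LL_sf(x)=\sum_{j\text{ acting on }x}\omega(j)\,(b+x_2)^{-s}\,\pi(M_j^{-1})f(h_jx).
\]
We write $t=\Im s$ and use the norm $\|f\|_t=\sup|f|+\Lip(f)/(1+|t|)$, with Lipschitz constants taken on each triangle. For $\Re s>5/2$ the operator is holomorphic in $s$, and linear and continuous in $\omega$ for $\|\cdot\|_*$.

We need two representations: the trivial one, and the direct sum $\pi_0$ over all $c\ge2$ of the functions of mean zero on the primitive vectors of $(\Z/c\Z)^3$. The latter has no nonzero invariant vector. Below, ``case (a)'' and ``case (b)'' refer to the hypotheses of Theorem \ref{thm:main}, with $\varepsilon$ small enough. In case (b) constants may depend on $\varepsilon'$.

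\begin{proposition}\label{prop:resolvent}
There are $0<\delta_0<1/2$ and $A\in\mathbb N$ such that $(1-\LL_s)^{-1}$ is holomorphic, of norm $O((1+|t|)^A)$, on $3-\delta_0\le\Re s\le4$, with one exception. For the trivial representation in case (a) there is one simple pole $3+\sigma(\omega)$, with $|\sigma(\omega)|\le\delta_0/2$, and the bound holds for $|s-3|\ge\delta_0$.
\end{proposition}

\begin{proof}
Suppose first that $\|\omega\|_\infty\le1$ and $s=3+it$. Lemma \ref{lem:basic} gives
\begin{equation}\label{eq:LY}
\sup|\LL_s^nf|\ll\sup|f|,\qquad \Lip(\LL_s^nf)\ll(1+|t|)\sup|f|+\rho^n\Lip(f).
\end{equation}

\emph{Large $t$.} Let $\|f\|_t\le1$, and take $n\asymp\log|t|$ with $n\ge\log|t|$ and $\rho^n\le t^{-2}$. Replacing $f(h_wx)$ by $f(h_w0)$ changes $\LL_s^nf$ by $O(1/|t|)$. The function $\log(y\cdot\hat x)-\log(y'\cdot\hat x)$ has gradient $\asymp|y-y'|$ and second derivatives $O(|y-y'|)$. Expanding the square and integrating by parts, we get
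\[
\int_P|\LL_s^nf|^2\ll t^{-2}+\sum_{|w|=|w'|=n}\frac{q(w)^{-3}q(w')^{-3}}{1+|t|\,|y(w)-y(w')|}\ll|t|^{-2\kappa_1}
\]
for some $0<\kappa_1<1$, by Lemma \ref{lem:nonconc} with $\eta=|t|^{-1/2}$. Comparing values of $|\LL_s^nf|$ with its averages over cylinders gives
\[
\sup|\LL_s^{2n}f|\ll\int_P|\LL_s^nf|+\rho^n\Lip(\LL_s^nf)\ll|t|^{-\kappa_1}.
\]
By \eqref{eq:LY}, $\|\LL_s^{3n}\|_t\ll|t|^{-\kappa_1}$.

On the disc $|z-3-it|<1/2$, the subharmonic function $\log\|\LL_z^{3n}\|_t$ is at most $O(\log|t|)$. On the vertical diameter it is at most $-\kappa_1\log|t|+O(1)$. By the two-constants theorem, $\|\LL_z^{3n}\|_t\ll|t|^{-\kappa_1/2}$ on a smaller disc of fixed radius. Allowing $\|\omega\|_\infty\le1+\varepsilon$ costs a factor $(1+\varepsilon)^{3n}$. So $\|\LL_z^{3n}\|_t\le1/2$ there when $|t|$ is large, and the Neumann series gives the claim.

\emph{Bounded $t$.} Return to $\|\omega\|_\infty\le1$ and $s=3+it$. We claim that $1-\LL_s$ is invertible unless $\pi$ is trivial, $\omega=1$ and $t=0$. By \eqref{eq:LY} the spectral radius is at most $1$. So if $1$ is in the spectrum, it is an approximate eigenvalue. Again by \eqref{eq:LY}, normalised approximate eigenfunctions have supremum bounded below. Their ultralimit is a Lipschitz function $f\ne0$ with $\LL_sf=f$, with values in an ultrapower of $\mathcal H$. By property (T) for $\SL_3(\Z)$ \cite{Kaz}, the ultrapower of $\pi_0$ has no nonzero invariant vector.

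Let $\mathfrak h$ be the density of $\mathfrak m$. By Lemma \ref{lem:basic}(ii) and \eqref{eq:LY} it is positive and Lipschitz on $P$. Put $u=f/\mathfrak h$. Then $u(x)$ is a convex combination, with positive coefficients, of the vectors
\[
\omega(w)\,(r(w)\cdot\hat x)^{-it}\,\pi(M_w^{-1})\,u(h_wx),\qquad |w|=n .
\]
The preimages of a point where $|u|$ is maximal are dense, so $|u|$ is constant, say $1$. By strict convexity all these vectors equal $u(x)$. For full $w$ it follows that
\[
\langle u(x),u(x')\rangle=\Big(\frac{y(w)\cdot\hat x}{y(w)\cdot\hat x'}\Big)^{-it}+O(\rho^{|w|})\qquad(x,x'\in P).
\]
Comparing long words ending in $(0,1)$ and in $(0,3)$ gives $t=0$, and then $u$ is constant. So $u$ is an eigenvector of every $\pi(M_j)$. The $M_j$ generate a group containing an elementary matrix and a cyclic permutation, and this group is $\SL_3(\Z)$. Since that group is perfect, $u$ is invariant. Hence $\pi$ is trivial and $\omega=1$, as claimed.

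Invertibility is an open condition, and $\{\|\omega\|_\infty\le1\}$ is compact for $\|\cdot\|_*$. This gives the assertion near $\Re s=3$, away from the excluded point.

At that point the operator is quasi-compact by \eqref{eq:LY} and \cite{Hnn}. The argument above and power-boundedness show that $1$ is a simple eigenvalue. Its perturbation $\lambda(s,\omega)$ is holomorphic, and
\begin{equation}\label{eq:deriv}
\partial_s\lambda(3,1)=-h(T)/3,\qquad \partial_\omega\lambda(3,1)\,\dot\omega=\int\dot\omega(j_1(x))\,d\mathfrak m(x).
\end{equation}
So $\lambda(s,\omega)=1$ has a single solution $s=3+\sigma(\omega)$ near $3$, which is the pole. Finally, for $\Re s\ge3+\delta_0$ we have $\|\LL_s^n\|_t\ll(1+\varepsilon)^n(3/4)^{\delta_0n}$.
\end{proof}

Let $\V$ be the set of primitive $v\in\Z^3$ with $0<v_1,v_2<v_0$. We place $x(v)=(v_1/v_0,v_2/v_0)$ in $P_1$ if $v_1<v_2$ and in $P_2$ otherwise. The preimages of $v\in\V$ in $\V$ are exactly the vectors $M_jv$ with $j$ acting on $x(v)$.

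Call $v\in\V$ a \emph{seed} if $Tv\notin\V$. Then $Tv$ has a zero entry. So a seed has at most two digits, and the sum of $v_0^{-s}$ over seeds converges for $s>2$. Each element of $\V$ is uniquely $M_wv$ with $v$ a seed. By Lemma \ref{lem:basic}(i),
\begin{equation}\label{eq:size}
|\omega(w)|\ll q(w)^{4\varepsilon},\qquad |W(v)|\ll v_0^{4\varepsilon}.
\end{equation}

\begin{proposition}\label{prop:count}
Let $K\ge1$, and let $g$ be smooth, supported in $[q/2,2q]$, with $g^{(k)}\ll_k(K/q)^{k+1}$ for all $k\ge0$. Let $r\in\mathcal C^*$ with $1\le r_0\le q$, and put $\mathcal E=K^{A+3}q^{-1}(r_0/q)^{\delta_0}$.
\begin{enumerate}[(i)]
\item If $F$ has mean zero on the primitive vectors modulo $c$, then
\[
\sum_{v\in\V}W(v)v_0^{-3}F(v)g(r\cdot v)\ll\|F\|_{\ell^2}\,\mathcal E .
\]
\item If $\omega=1$ and $\tau=1$, then $\sum_{v\in\V}v_0^{-3}g(r\cdot v)=\zeta(3)^{-1}\int g(u)\,du/u+O(\mathcal E)$.
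\item For $r=(1,0,0)$,
\[
\sum_{v\in\V}W(v)v_0^{-3}g(v_0)=\frac{C(\omega,\tau)}{\zeta(3)}\int g(u)u^{\sigma(\omega)-1}du+O(\mathcal E).
\]
In case (b) the main term is absent. In case (a), $C$ and $\sigma$ have the regularity and the special values stated in Theorem \ref{thm:main}.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $F$ as in (i), or $F=1$ with the trivial representation. Put $f_z(x)=(r\cdot\hat x/r_0)^{-z}F$. Grouping the vectors by their seeds gives, for $\Re z=1$,
\[
\sum_{v\in\V}\frac{W(v)F(v)}{v_0^{3}(r\cdot v)^{z}}=r_0^{-z}\sum_{v\text{ seed}}\frac{W(v)}{v_0^{3+z}}\,\big[(1-\LL_{3+z})^{-1}f_z\big](x(v))(v\bmod c).
\]
The Mellin transform of $g$ is $O(K^{A+3}q^{\Re z-1}(1+|z|)^{-A-2})$. Apply Mellin inversion and move the contour to $\Re z=-\delta_0$. The new integral gives the error terms.

We define $C(\omega,\tau)/\zeta(3)$ as the residue for $F=1$ and $r=(1,0,0)$. Its regularity follows from perturbation theory, and its reality from symmetry under conjugation. For $\omega=1$ the pole is at $z=0$, where $f_0=1$. The residue is then independent of $r$, and equals
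\[
\frac{3}{h(T)}\sum_{v\text{ seed}}W(v)v_0^{-3}\,\mathfrak h(x(v)).
\]
This is positive when $\tau$ is the indicator of $(1,0,0)$, because of the seed $(2,1,1)$. It is $1/\zeta(3)$ when $\tau=1$, because $\sum\varphi_2(k)k^{-s}=\zeta(s-2)/\zeta(s)$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Multiplicities of rows}
We first make Lebesgue measure stationary for a random walk. This device goes back to Furstenberg; see \cite{CM} for Gibbs measures.

\begin{lemma}\label{lem:walk}
There is a probability $\varpi$ on nonempty full words such that $\sum_w\varpi(w)(h_w)_*\Leb=\Leb$ on $I$ and $\sum_w\varpi(w)q(w)^\eta<\infty$ for some $\eta>0$. The matrices $M_w$ with $\varpi(w)>0$ generate a Zariski dense subgroup of $\SL_3$.
\end{lemma}

\begin{proof}
Fix $k\ge3$ with $\Lip(h_u)\le1/4$ for $|u|=k$. We define positive functions $g_w$ on $I_w$, for $|w|$ divisible by $k$, starting from $g_\emptyset=1$. For $|u|=k$ put $\tilde g=J_u\cdot g_w\circ h_u$. Let $\varpi(wu)=\frac12\inf\tilde g$ if $u$ is full and $\varpi(wu)=0$ otherwise, and set $g_{wu}=\tilde g-\varpi(wu)$. By induction,
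\[
\Leb=\sum_{0<|w|\le kn}\varpi(w)(h_w)_*\Leb+\sum_{|w|=kn}(h_w)_*(g_w\Leb).
\]
Also $\Lip(\log g_{wu})\le2(5+\frac14\Lip(\log g_w))$, so $\Lip(\log g_w)\le20$ for all $w$. Hence $\varpi(wu)\gg\int g_w$ for $u=(1,2)^k$, and the mass of the second sum decays exponentially in $n$. This proves stationarity. Since $\varpi(w)\le q(w)^{-3}$, we have $\sum_{|w|=kn}\varpi(w)q(w)^{1/2}\le C^{kn}$. H\"older's inequality now gives the moment bound.

Changing the first or the last digit of a word of length $k$ produces the elementary matrices in positions $(0,1)$, $(2,1)$, $(1,0)$ and $(2,0)$. So the Zariski closure contains the stabiliser of the column $e_2$, and hence that of the independent vector $M_we_2$. The Lie algebras of these two stabilisers span $\mathfrak{sl}_3$.
\end{proof}

We recall three known results. Consider a random walk on $\SL_3(\Z)$ with finite logarithmic moment, whose support generates a Zariski dense subgroup. Let $\lambda_1>\lambda_2>\lambda_3$ be its Lyapunov exponents, $\chi_{ij}=\lambda_i-\lambda_j$, and $h$ its asymptotic entropy. The products $g_1\cdots g_n$ converge to a flag, consisting of a point $y$ and a line $\ell\ni y$ of the projective plane. Let $\nu$ be the law of $y$, and $\nu^-$ the corresponding law for the inverse matrices. Neither measure charges a line. The Furstenberg entropy $\kappa\le h$ of $\nu$ satisfies $\mathrm I(y;g_1,\dots,g_n)=n\kappa$, where $\mathrm I$ is mutual information.

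\begin{enumerate}
\item[(F1)] (Ledrappier--Lessa \cite[Corollaries 2.4 and 2.5]{LL}.) There are $\gamma_1,\gamma_2\in[0,1]$ such that $\nu$ has exact dimension $\gamma_1+\gamma_2$ and $\kappa=\gamma_1\chi_{12}+\gamma_2\chi_{13}$. The projection of $\nu$ from $\nu^-$-almost every point has dimension $\gamma_1$.
\item[(F2)] (\cite[Theorem 1.6]{LL}, with Ledrappier's theorem \cite{Led} that the flag has Furstenberg entropy $h$.) The conditional law of $\ell$ given $y$ has exact dimension $(h-\kappa)/\chi_{23}$. In particular $h-\kappa\le\chi_{23}$.
\item[(F3)] (Orponen \cite{Orp,Orp2}.) Let a compactly supported measure on $\R^2$ have finite $s$-energy, with $1<s<2$. The points outside its support from which its radial projection is not absolutely continuous form a set of dimension at most $2-s$.
\end{enumerate}

We apply these to $g_i=M_{w_i}^{\mathsf T}$, where the $w_i$ are independent with law $\varpi$. The sequence $w_1w_2\cdots$ is the expansion of a Lebesgue typical point. So the $\lambda_i$ are proportional to the exponents of the algorithm, and $\lambda_2<0$ by Broise-Alamichel--Guivarc'h \cite{BG}.

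\begin{lemma}\label{lem:entropy}
For this walk, $\kappa\ge3\lambda_1$.
\end{lemma}

\begin{proof}
Transposition and inversion do not change $h$. For the walk $M_{w_i}$ the stationary measure is $\Leb$, whose Furstenberg entropy is $-\sum\varpi(w)\int\log J_w=3\lambda_1$. Hence $h\ge3\lambda_1=\chi_{12}+\chi_{13}$, and we may assume $\kappa<h$.

\emph{Step 1: $\gamma_1=1$.} By (F2), $\kappa\ge2\chi_{12}$. By (F1), $\dim\nu\ge2\chi_{12}/\chi_{13}$, which exceeds $1$ because $\lambda_2<0$. For the inverse walk the gaps $\chi_{12}$ and $\chi_{23}$ are exchanged. The same reasoning gives $\dim\nu^-\ge(h-\chi_{12})/\chi_{13}\ge1$.

Fix $1<s<\dim\nu$, and exhaust $\nu$ by compact sets on which it has finite $s$-energy. Apply (F3) to the intersections of these sets with all rational closed discs. The exceptional sets are $\nu^-$-null. So the projection of $\nu$ from $\nu^-$-almost every point is absolutely continuous, and $\gamma_1=1$.

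\emph{Step 2: $\gamma_2\ge\gamma_1$.} Take two copies $(g_i)$ and $(g_i')$ of the walk with the same limit point $y$, independent given $y$. By (F2) the conditional law of $\ell$ has no atoms, so $\ell\ne\ell'$ almost surely. (Transversality is exploited in a similar way in \cite{HR}.)

Put $X=(g_1,\dots,g_n)$ and $G_n=g_1\cdots g_n$, and define $X'$ and $G_n'$ likewise. By Lemma \ref{lem:basic}(i), $|G_nz|\asymp\|G_n\||z|$ on $\mathcal C^*$. So the projective triangle $G_n\mathcal C^*$, which contains $y$, has diameter at most $e^{-\chi_{12}n+o(n)}$. By Oseledets' theorem, $G_n^{\mathsf T}$ maps the unit normal of $\ell$ to a vector of length $e^{\lambda_3n+o(n)}$. So the triangle lies within $e^{-\chi_{13}n+o(n)}$ of $\ell$. Consequently $G_n\mathcal C^*\cap G_n'\mathcal C^*$ has diameter at most $e^{-\chi_{13}n+o(n)}$, almost surely.

For $i=2,3$ let $Y_i$ be the cell containing $y$ in a grid of mesh $e^{-\chi_{1i}n}$, and write $\mathrm H$ for Shannon entropy. Exact dimensionality gives $\mathrm H(Y_i)=n\chi_{1i}\dim\nu+o(n)$. By the diameter bounds, $\mathrm H(Y_2\mid X)$, $\mathrm H(Y_2\mid X')$ and $\mathrm H(Y_3\mid X,X')$ are $o(n)$. Conditional independence now gives
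\[
2n\kappa=\mathrm I(X;X')+\mathrm I(y;X,X')\ge\mathrm H(Y_2)+\mathrm H(Y_3)-o(n).
\]
Thus $2\kappa\ge(\gamma_1+\gamma_2)(\chi_{12}+\chi_{13})$. By (F1) this says that $(\gamma_2-\gamma_1)\chi_{23}\ge0$.

Therefore $\gamma_1=\gamma_2=1$ and $\kappa=3\lambda_1$.
\end{proof}

\begin{proposition}\label{prop:rows}
For each $\eta>0$ there is $\eta'>0$ with the following property. For large $n$ there is a set $\mathcal G_n$ of tuples $(w_1,\dots,w_n)$ with $\varpi^{\otimes n}(\mathcal G_n)\ge1-e^{-\eta'n}$, on which $|\log q(w_1\cdots w_n)-\lambda_1n|\le\eta n$, and such that for every $r$
\[
\varpi^{\otimes n}\{(w_i)\in\mathcal G_n:r(w_1\cdots w_n)=r\}\le e^{-(3\lambda_1-\eta)n}.
\]
\end{proposition}

\begin{proof}
The condition on $q(w_1\cdots w_n)$ fails with exponentially small probability. This follows from Lemma \ref{lem:basic}(i) and Cram\'er's theorem, applied to long blocks.

By the Donsker--Varadhan formula for $\mathrm I(y;g_1)$ and Lemma \ref{lem:entropy}, there is a bounded function $F(g,z)$, continuous in the projective point $z$, with
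\[
\E F(g_1,y)-\log\int\E\,e^{F(g_1,z)}\,d\nu(z)>3\lambda_1-\eta/2 .
\]
Subtract $\log\E\,e^{F(g_1,z)}$ from $F(g,z)$. Then $\E\,e^{F(g_1,z)}=1$ for every $z$, and $\E F(g_1,y)>3\lambda_1-\eta/2$ by Jensen's inequality.

Let $z_i$ be the projective class of $r(w_1\cdots w_i)$, so that $z_i=g_iz_{i-1}$. In defining $\mathcal G_n$ we impose the further condition
\[
\sum_{i\le n}F(g_i,z_i)\ge(3\lambda_1-\eta)n .
\]
For $i\ge k$, the term $F(g_i,z_i)$ is at least the infimum of $F(g_i,\cdot)$ on $g_i\cdots g_{i-k+1}\mathcal C^*$. For large fixed $k$ this infimum has mean greater than $3\lambda_1-\eta/2$. Hoeffding's inequality, in each residue class of $i$ modulo $k$, shows that the condition fails with exponentially small probability.

If the final row is $r$, then $z_i=g_{i+1}^{-1}\cdots g_n^{-1}r$. Insert this formula in $\prod_i\varpi(w_i)e^{F(g_i,z_i)}$, and sum over all $w_1$, then all $w_2$, and so on. The result is $1$, which gives the last assertion.
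\end{proof}

\subsection{A bilinear estimate}
Fix $0<\xi\le10^{-5}$, let $q$ be large, and put $K=q^{12\xi}$. Write $e(u)=e^{2\pi iu}$, and let $\mathcal R_c(k)=\sum_{(a,c)=1}e(ak/c)$ be the Ramanujan sum modulo $c$. Fix an even Schwartz function $\psi$ with $\1_{[-1,1]}\le\hat\psi\le\1_{[-2,2]}$, and put $\psi_q(u)=\frac Kq\psi(\frac{Ku}q)$. The minor arc kernel is
\begin{equation}\label{eq:kernel}
\mathcal K(k)=\1_{k=0}-\psi_q(k)\sum_{c\le K}\mathcal R_c(k)=\int_0^1E(\theta)e(k\theta)\,d\theta .
\end{equation}
Here $E(\theta)=1-\sum\hat\psi(\frac qK(\theta-\frac ac))$, summed over reduced fractions with $c\le K$. Thus $0\le E\le1$. The function $E$ vanishes within $K/q$ of these fractions, and equals $1$ at distance more than $2K/q$ from them.

\begin{proposition}\label{prop:bilinear}
Let $RV=q$, and suppose that $H=V^2/R$ lies in $[q^\xi,q^{3\xi}]$. Let $|\beta|\le1$ be supported on the $v\in\V$ with $V/12\le v_0\le2V$. Then
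\[
\sum_{r\in\Z^3,\ |r|\le4R}\Big|\sum_v\beta(v)\,\mathcal K(r\cdot v-q)\Big|^2\ll_\xi RV^4q^{-\xi}.
\]
\end{proposition}

\begin{proof}
Note that $V=(qH)^{1/3}$. Take a Schwartz function $\Phi\ge\1_{|r|\le4}$ with $\hat\Phi$ supported in the unit ball. By Poisson summation, the left side is at most $\sum_{v,v'}\beta(v)\overline{\beta(v')}G(v,v')$, where
\[
G(v,v')=R^3\sum_{l\in\Z^3}\iint_{[0,1]^2}E(\theta)E(\theta')\,e(-q(\theta+\theta'))\,\hat\Phi\big(R(l-\theta v-\theta'v')\big)\,d\theta\,d\theta'.
\]
If $v=v'$, only $l\in\Z v$ contribute, since other lattice points are at distance at least $1/|v|>1/R$ from $\R v$. So $G(v,v)\ll R^2/V$, and the diagonal contributes $O(RV^4/H)$.

Let $v\ne v'$, put $m=v\times v'\ne0$, and let $g$ be the greatest common divisor of its entries. We let $l$ run over $\Z^3/(\Z v+\Z v')$ and integrate over $\R^2$. Each class contributes $O(R/|m|)$. The \emph{height} $h=l\cdot m$ is a multiple of $g$, and there are $g$ classes of each height. Only heights $|h|\le|m|/R\ll H$ contribute. Write $G=G^0+G^1$ for the parts with $h=0$ and $h\neq0$. Then
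\begin{equation}\label{eq:trivial}
G^0\ll gR/|m|,\qquad G^1\ll1 .
\end{equation}

\emph{Step 1: height zero.} Write $m=gn$. For given $m$ there are $O(V^2/|n|)$ pairs. Indeed, $v$ lies in a plane lattice of covolume $|n|$ which contains two independent vectors of length $O(V)$, and $v'$ is then determined modulo $\Z v$. By \eqref{eq:trivial}, the pairs with $|m|\le V^2K^{-1/6}$ contribute
\[
\ll RV^2\sum_{g}\ \sum_{0<|n|\le V^2K^{-1/6}/g}|n|^{-2}\ll RV^4K^{-1/6}\log q .
\]

Now let $|m|>V^2K^{-1/6}$. We have $v'\equiv\lambda v\pmod g$ for a unit $\lambda$. The classes of height zero are $l=\frac ac(v'-\lambda v)$, with $c\mid g$ and $a$ a unit modulo $c$. On the support of the integrand, $(\theta,\theta')$ is within $O(K^{1/6}/q)$ of $(-\lambda a/c,a/c)$. So $E(\theta)E(\theta')$ vanishes if $c\le K$. It equals $1$ if $c>K$, because $c\ll V^2$ and $K^2V^2=o(q)$. Hence
\[
G^0\ll\frac{RK^{1/6}}{V^2}\sum_{c\mid g,\ c>K}|\mathcal R_c(q(\lambda-1))| .
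\]
The summand is at most $(c,q)\,d$, where $d=(c,\lambda-1)$, and $v\equiv v'\pmod d$.

By the count above, $O(V^6/c^2)$ pairs have $c\mid g$. Also $O(V^6/d^3)$ pairs of distinct vectors are congruent modulo $d$. So $O(V^6c^{-4/3}d^{-1})$ pairs satisfy both conditions. Summing over $c\ll V^2$ and $d\mid c$, we obtain a contribution
\[
\ll RV^4K^{1/6}q^{o(1)}\sum_{c>K}(c,q)\,c^{-4/3}\ll RV^4K^{-1/6}q^{o(1)} .
\]
Both contributions are acceptable.

\emph{Step 2: a formula for nonzero heights.} Here $E(\theta)=E(\theta')=1$ on the support. Indeed, suppose that $|\theta-a/c|\le2K/q$ with $c\le K$. Then the integer vector $(cl-av)\times v'$ has length $O(K^2V/R)=o(1)$. So it vanishes, which forces $h=0$. The same applies to $\theta'$.

Write $v=(x,v_1,v_2)$, $v'=(y,v_1',v_2')$ and $N=v_1v_2'-v_1'v_2$. Put $L=q^{4\xi}$ and $Z=L^{12}$. Let $N^\flat$ be the product of the primes that divide $N$ exactly once and do not divide $D=qv_1v_1'(v_1-v_1')$. Call $(v_1,v_2,v_1',v_2')$ \emph{good} if
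\[
v_1\ge V/L,\quad v_1\ne v_1',\quad (v_1,v_1')\le L,\quad |N|\ge V^2/Z,\quad |N|/N^\flat\le Z .
\]
The first three conditions fail for $O(V^4/L)$ quadruples. When they hold, the form $v_1'x-v_1y$ takes each value $O(L^2)$ times on a box of side $O(V)$. The quotient $|N|/N^\flat$ is a squarefull number times a divisor of $D$. So the last two conditions fail for $O(V^2Z^{-1/4})$ values of $N$. Thus $O(V^4/L)$ quadruples are not good. By \eqref{eq:trivial} they contribute $O(V^6/L)$, and $V^6/L\le RV^4q^{-\xi}$.

Fix a good quadruple and a height $0<|h|\ll H$. Let $\Xi$ be the group of $(\theta,\theta')\in(\R/\Z)^2$ with $\theta(v_1,v_2)+\theta'(v_1',v_2')\in\Z^2$. It has order $|N|$. The classes of height $h$ are the integral vectors of the form $\theta v+\theta'v'+(h/N,0,0)$ with $(\theta,\theta')\in\Xi$. Their contribution to $G^1$ is $\mathcal I(x,y)S(x,y)$, where
\begin{align*}
\mathcal I(x,y)&=R^3\iint_{\R^2}e(-q(u+u'))\,\hat\Phi\big(R((h/N,0,0)-uv-u'v')\big)\,du\,du',\\
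S(x,y)&=\sum_{(\theta,\theta')\in\Xi,\ \theta x+\theta'y+h/N\in\Z}e(-q(\theta+\theta')).
\end{align*}
Write $\hat\Phi$ as a Fourier integral in its first variable. This expresses $\mathcal I$ as a superposition of products of a character in $x$ and a character in $y$, with total mass $O(R/|N|)=O(Z)$.

Put $N_2=N^\flat/(N^\flat,h)$ and $N_1=|N|/N_2$. These are coprime, with $N_1\ll Z^2$ and $N_2\gg V^2/Z^3$. The sum $S$ factors accordingly. The first factor depends only on $x,y$ modulo $N_1$, and is at most $N_1$ in modulus. The $N_2$-part of $\Xi$ is generated by $(v_1',-v_1)/N_2$. So the second factor is $f(v_1'x-v_1y)$, where
\[
f(z)=\1_{(z,N_2)=1}\,e(b\bar z/N_2).
\]
Here $b$ is a unit modulo $N_2$ independent of $x,y$, and $\bar z$ is the inverse of $z$.

\emph{Step 3: cancellation.} We claim that, for $|a_x|,|b_y|\le1$ supported in $[1,2V]$,
\begin{equation}\label{eq:weil}
\sum_{x,y}a_xb_y\,f(v_1'x-v_1y)\ll Z^5V^{2-1/8}.
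\end{equation}
Let $U=\lfloor V^{1/2}\rfloor$, and let $B_z$ be the matrix $(f(z+v_1'i-v_1j))_{1\le i,j\le U}$. Shift $(x,y)$ by $(i,j)$ and average over $i,j$. The form $v_1'x-v_1y$ takes each residue modulo $N_2$ at most $O(Z^4)$ times. So the sum is
\[
\ll\frac{Z^4}U\sum_{z\bmod N_2}\|B_z\|\ll\frac{Z^4V^2}U\Big(\frac1{N_2}\sum_{z\bmod N_2}\operatorname{tr}(B_zB_z^*)^2\Big)^{1/4}.
\]
Expanding the trace gives $U^4$ complete sums
\[
\sum_{z\bmod N_2}f(z)\overline{f(z+s)}\,\overline{f(z+t)}f(z+s+t),\qquad s=v_1'(i'-i),\quad t=-v_1(j'-j).
\]
Modulo a prime $p\nmid2st$, the function $\frac1z-\frac1{z+s}-\frac1{z+t}+\frac1{z+s+t}$ has between one and four poles, all simple. So Weil's bound \cite{Wei} for the sum modulo $p$ is $O(\sqrt p)$. Since $N_2$ is squarefree, the complete sum is $O(q^{o(1)}U\sqrt{N_2})$ if $i\ne i'$ and $j\ne j'$. The mean of the trace is therefore
\[
\ll U^3+q^{o(1)}U^5N_2^{-1/2}\ll U^3Z^2,
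\]
and \eqref{eq:weil} follows.

Now split $x$ and $y$ into classes modulo $N_1$, apply \eqref{eq:weil}, and sum over heights and good quadruples. The total is $\ll V^4HZN_1^3Z^5V^{2-1/8}\ll Z^{13}V^{6-1/8}$. This is $O(V^6/L)$, since $Z^{13}L=q^{628\xi}$ and $V\ge q^{1/3}$.
\end{proof}

\subsection{The quasi-power estimate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $q$ is large. Choose $\xi$ so small that $K^{A+7}\le q^{\delta_0/6}$. Apply Proposition \ref{prop:rows} with $n=\lfloor\frac23(1-\xi)\lambda_1^{-1}\log q\rfloor$ and $\eta=\xi\lambda_1/20$. Below, an error is called \emph{negligible} if it is $O(q^{-1-\delta_1+O(\varepsilon)})$ with $\delta_1>0$ independent of $\varepsilon$. In case (b) we take $\varepsilon=0$.

For a tuple in $\mathcal G_n$ write $w$ for its concatenation and $\varpi_n$ for its probability. For $u\in\V$ define
\[
\Theta(u)=\sum_{\mathcal G_n}\varpi_n\sum_{v\in\V:\ M_wv=u}(u_0/v_0)^3 .
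\]
The factor $(u_0/v_0)^3$ is the density of $(h_w)_*\Leb$ at $x(u)$. The weighted sum of these densities over all tuples is lower semicontinuous, and equals $1$ almost everywhere by Lemma \ref{lem:walk}. Hence $0\le\Theta\le1$. Put
\[
b_W(k)=k^{-3}\sum_{u\in\V,\ u_0=k}W(u),\qquad a_W(k)=k^{-3}\sum_{u\in\V,\ u_0=k}\Theta(u)W(u).
\]
Write $a_1,b_1$ for the case $W=1$. By \eqref{eq:size},
\begin{equation}\label{eq:compare}
|b_W(k)-a_W(k)|\ll k^{4\varepsilon}\big(b_1(k)-a_1(k)\big).
\end{equation}
Since $W(M_wv)=\omega(w)W(v)$, we have
\[
a_W(k)=\sum_{r}\alpha(r)\sum_{v\in\V,\ r\cdot v=k}W(v)v_0^{-3},\qquad \alpha(r)=\sum_{\mathcal G_n,\ r(w)=r}\varpi_n\,\omega(w).
\]
Proposition \ref{prop:rows} gives $\sum|\alpha(r)|\ll q^{O(\varepsilon)}$ and $\alpha(r)\ll r_0^{-3}q^{\xi/5+O(\varepsilon)}$.

\emph{Minor arcs.} Split the support of $\alpha$ into $O(\log q)$ ranges $R\le r_0<2R$. In each of them $V=q/R$ satisfies the hypothesis of Proposition \ref{prop:bilinear}, and $r\cdot v\in[q/2,2q]$ implies $V/12\le v_0\le2V$. By Cauchy--Schwarz, the sum of $\alpha(r)W(v)v_0^{-3}\mathcal K(r\cdot v-q)$ over these ranges of $r$ and $v$ is
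\[
\ll q^{O(\varepsilon)}\,(R^{-3}q^{\xi/5})^{1/2}\,V^{-3}\,(RV^4q^{-\xi})^{1/2}=q^{-1-2\xi/5+O(\varepsilon)}.
\]
Fix a smooth $\chi$ with $\1_{[3/4,3/2]}\le\chi\le\1_{[1/2,2]}$ and put $g(u)=\psi_q(u-q)\chi(u/q)$. The cutoff changes $\psi_q(u-q)$ by $O(q^{-100})$. By \eqref{eq:kernel}, up to a negligible error,
\[
a_W(q)=\sum_{c\le K}\sum_r\alpha(r)\sum_{v\in\V}W(v)v_0^{-3}\,\mathcal R_c(r\cdot v-q)\,g(r\cdot v).
\]

\emph{Major arcs.} The row $r$ is primitive. By M\"obius inversion, the mean of $\mathcal R_c(r\cdot v-q)$ over primitive $v$ modulo $c$ is $\mu(c)\mathcal R_c(q)/\varphi_3(c)$. By Proposition \ref{prop:count}(i), replacing the function by its mean costs in total $O(K^{A+7}q^{-1-\delta_0/3+O(\varepsilon)})$, which is negligible. The sum of the means is, up to $O(1/K)$,
\[
\mathfrak S(q)=\prod_p\Big(1-\frac{\mathcal R_p(q)}{p^3-1}\Big)=\zeta(3)\,\frac{\varphi_2(q)}{q^2}.
\]
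So $a_W(q)=\mathfrak S(q)\sum_ka_W(k)g(k)$, up to a negligible error.

\emph{Removing $\Theta$.} We have $|g|\ll g^+$, where
\[
g^+(u)=\frac Kq\Big(1+\frac{K^2(u-q)^2}{q^2}\Big)^{-1}\chi(u/q).
\]
Apply Proposition \ref{prop:count}(ii) to $g^+$, for $(1,0,0)$ and for each row $r(w)$. Its main term does not depend on the row. So, up to a negligible error,
\[
\sum_k\big(b_1(k)-a_1(k)\big)g^+(k)=\frac{1-\varpi^{\otimes n}(\mathcal G_n)}{\zeta(3)}\int g^+(u)\frac{du}u .
\]
The right side is itself negligible. By \eqref{eq:compare} we may therefore replace $a_W(k)$ by $b_W(k)$ in the sum against $g$. Proposition \ref{prop:count}(iii) then gives, up to a negligible error,
\begin{equation}\label{eq:final}
a_W(q)=C(\omega,\tau)\,\varphi_2(q)\,q^{\sigma(\omega)-3}\big(1+O(1/K)\big),
\end{equation}
with no main term in case (b).

Only $O(q)$ elements of $\Omega_q$ lie outside $\V$, so $b_1(q)=\varphi_2(q)q^{-3}+O(q^{-2})$. The case $W=1$ of \eqref{eq:final} thus shows that $b_1(q)-a_1(q)$ is negligible. By \eqref{eq:compare}, formula \eqref{eq:final} holds for $b_W(q)$ as well.

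Multiply by $q^3/\varphi_2(q)$ and put $\delta=\frac12\min(\delta_1,\xi)$. Finally take $\varepsilon$ so small that the exponents $O(\varepsilon)$ are at most $\delta$ and $|\sigma(\omega)|\le\delta/2$.
\end{proof}

\subsection{Deducing the limit theorems}

\begin{proof}[Proof of Theorem \ref{thm:laws}]
We follow the quasi-power method of \cite{Hwa,BV}. Apply Theorem \ref{thm:main}(a) with $\omega=e^{\langle z,\mathbf c\rangle}$ and $\tau=1$. Uniformly for $z$ near $0$ in $\C^d$,
\begin{equation}\label{eq:qp}
\E_q\big(e^{\langle z,\overline N\rangle}\big)=C(z)\,q^{\sigma(z)}\big(1+O(q^{-\delta/2})\big),
\end{equation}
where $C$ and $\sigma$ are holomorphic, $C(0)=1$ and $\sigma(0)=0$. By \eqref{eq:deriv}, $\nabla\sigma(0)=\Lambda$. Let $\Sigma$ be the Hessian of $\sigma$ at $0$. Taking logarithms and using Cauchy's estimates gives (i). Markov's inequality, with $z$ a small real multiple of a basis vector, gives (ii).

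By (i), $\Sigma$ is positive semidefinite. Suppose that $\langle u,\Sigma u\rangle=0$ for some real $u\ne0$. Then $\langle u,\overline N\rangle$ has bounded variance. So $|\E_qe^{it\langle u,\overline N\rangle}|\ge1/2$ for all $q$ and all small $t$. But the weight $e^{it\langle u,\mathbf c\rangle}$ is not identically $1$ for small $t\neq0$, and this contradicts Theorem \ref{thm:main}(b). Hence $\Sigma$ is positive definite.

The convergence in (iii) now follows from \eqref{eq:qp} and L\'evy's continuity theorem. The rate is given by Hwang's theorem \cite{Hwa}, whose hypotheses are \eqref{eq:qp} and $\Sigma\ne0$.

For (iv), write
\[
\PP_q(\overline N=k)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}e^{-i\langle t,k\rangle}\,\E_q\big(e^{i\langle t,\overline N\rangle}\big)\,dt .
\]
The values of $\mathbf c$ generate $\Z^d$. So Theorem \ref{thm:main}(b) bounds the integrand by a negative power of $q$ outside a small fixed ball about $0$. Inside the ball, \eqref{eq:qp} gives, for some $c>0$,
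\[
\E_q\big(e^{i\langle t,\overline N\rangle}\big)=q^{\,i\langle t,\Lambda\rangle-\langle t,\Sigma t\rangle/2}+O\big((|t|+|t|^3\log q)\,q^{-c|t|^2}+q^{-\delta/2}\big).
\]
Integrating in $t$ proves (iv).
\end{proof}

\end{document}
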